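# Conic bundles are determined by their groups of birational transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a complex variety birational to a conic bundle, and let $Y$ be any complex variety. We prove that if $\operatorname{Bir}(X)$ and $\operatorname{Bir}(Y)$ are isomorphic as abstract groups, then $X$ and $Y$ are birational up to an automorphism of $\mathbb C$. More precisely, on the stabilizer of each conic bundle structure, the group isomorphism is induced by a unique isomorphism of function fields. For smooth cubic threefolds this answers a question of Cantat.

## 1. Introduction

Varieties are irreducible and defined over $\mathbb C$ unless another field is named. We identify $\operatorname{Bir}(X)$ with $\operatorname{Aut}(\mathbb C(X)/\mathbb C)$.

Say that $\operatorname{Bir}(X)$ *determines* $X$ if, for every variety $Y$ of any dimension, $\operatorname{Bir}(X)\cong\operatorname{Bir}(Y)$ implies that the fields $\mathbb C(X)$ and $\mathbb C(Y)$ are isomorphic. Such a field isomorphism always preserves $\mathbb C$ [CERUvS, Lemma 2.1]. So the conclusion means that $Y$ is birational to a conjugate $X^\tau$ with $\tau\in\operatorname{Aut}(\mathbb C)$. Conjugate varieties have isomorphic groups, so one cannot ask for more.

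**Previous results.** Déserti [D] proved that every automorphism of $\operatorname{Bir}(\mathbb P^2)$ is induced by an automorphism of the function field. Cantat [C] showed that $\operatorname{Bir}(\mathbb P^n)$ characterizes $\mathbb P^n$ among varieties of dimension at most $n$. Regeta, Urech and van Santen [RUvS2] removed the bound on the dimension and showed that the group detects ruledness. The strongest result is due to Chen, Esser, Regeta, Urech and van Santen [CERUvS]: $\operatorname{Bir}(X)$ determines $X$ if $X$ is ruled, and never does if $X$ is not uniruled.

The proofs in [RUvS2] and [CERUvS] rest on unipotent subgroups of $\operatorname{Bir}(X)$, which exist only when $X$ is ruled. To my knowledge, no non-ruled variety was known to be determined by its group. The paper [CERUvS] asks which ones are (Question 3.6), singles out conic bundles, and records Cantat's question whether a smooth cubic threefold is determined by its group (Example 3.5).

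**New results.** A *conic bundle structure* on $X$ is a subfield $\mathbb C\subset K\subset\mathbb C(X)$ such that $\mathbb C(X)$ is the function field of a smooth conic over $K$. Geometrically, it is a rational fibration of $X$ in rational curves. Put
$$\Gamma_K=\operatorname{Aut}(\mathbb C(X)/K),\qquad J_K=\{g\in\operatorname{Bir}(X): g(K)=K\}.$$

**Theorem A.** *Let $X,Y$ be varieties and $\Xi:\operatorname{Bir}(X)\to\operatorname{Bir}(Y)$ an isomorphism of abstract groups. For every conic bundle structure $K$ on $X$ there is a unique field isomorphism $\theta_K:\mathbb C(X)\to\mathbb C(Y)$ such that*
$$\Xi(g)=\theta_K\,g\,\theta_K^{-1}\qquad\text{for all } g\in J_K .$$

**Corollary B.**

1. *$\operatorname{Bir}(X)$ determines $X$ whenever $X$ has a conic bundle structure. This includes all smooth cubic hypersurfaces of dimension at least $2$, and all varieties fibred in smooth quadrics of positive dimension.*
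2. *Two smooth cubic threefolds $X,X'$ have isomorphic groups of birational transformations if and only if $X'\cong X^\tau$ for some $\tau\in\operatorname{Aut}(\mathbb C)$.*
3. *Every isomorphism $\operatorname{Bir}(X)\to\operatorname{Bir}(Y)$ induces a bijection between the conic bundle structures on $X$ and those on $Y$.*
4. *If $X$ is a conic bundle over a non-uniruled base, then $\operatorname{Aut}(\operatorname{Bir}(X))$ is the group of all automorphisms of the field $\mathbb C(X)$.*

In Theorem A one cannot replace $J_K$ by $\operatorname{Bir}(X)$. For $\mathbb P^3$ and for cubic threefolds, Zikas [Z] constructed automorphisms of $\operatorname{Bir}(X)$ that are not induced by any automorphism of the function field.

We also extend the negative result of [CERUvS].

**Theorem C.** *Suppose that every algebraic family in $\operatorname{Bir}(X)$ parametrized by an open subset of $\mathbb A^1$ is constant. Then $\operatorname{Bir}(X\times V)=\operatorname{Bir}(X)$ for a very general quartic surface $V$. In particular $\operatorname{Bir}(X)$ does not determine $X$.*

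The hypothesis holds if $X$ is not uniruled, and also if $\operatorname{Bir}(X)$ is countable. Some threefolds fibred in del Pezzo surfaces have finite $\operatorname{Bir}(X)$ [P]. So Corollary B(1) does not extend from fibrations in rational curves to fibrations in rational surfaces.

**Outline.** The essential case is a conic with no $K$-point. Then $\Gamma_K$ is a union of anisotropic tori over $K$.

- In §4 we show that $\Xi$ sends each of these tori to the translation group of a fibration of $Y$ in torsors under tori.
- In §5 a degeneration argument shows that all these fibrations coincide.
- In §6 we identify their common generic fibre as the Weil restriction of a conic, along a field extension of some degree $n$.
- The abstract group $\Gamma_K$ cannot detect $n$. In §7 we prove $n=1$ by comparing the centralizers of one involution in $\operatorname{Bir}(X)$ and in $\operatorname{Bir}(Y)$.

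The idea of transporting self-centralizing subgroups and passing to their identity components is taken from [RUvS2].

## 2. Preliminaries

Write $M=\mathbb C(X)$ and $E=\mathbb C(Y)$. Fix $\Xi$ and $K$ as in Theorem A, and put $\Gamma=\Gamma_K$, $J=J_K$.

### Conics

We have $M=K(Q)$, where $Q$ is the conic $x^2=0$ in the projective plane of pure quaternions of a quaternion algebra $D$ over $K$. Moreover $\Gamma=D^*/K^*$. We use three facts.

**(C1)** Every infinite subgroup of $\Gamma$ has fixed field $K$. So an automorphism of $M$ that normalizes such a subgroup preserves $K$.

**(C2)** Isomorphisms of pairs $(M,K)\to(M',K')$ correspond to ring isomorphisms $D\to D'$, compatibly with the induced maps $\Gamma\to\Gamma'$.

**(C3)** An automorphism of the field $M$ that commutes with $\Gamma$ is trivial.

The first two are standard. For the third, let $\gamma$ be the corresponding automorphism of $D$, so that $\gamma(x)\in K^*x$ for all $x\in D^*$. Apply this to a noncentral unit $x$ and to a unit $x+m$ with $0\ne m\in\mathbb Z$. We get $\gamma(x)=x$, and such elements $x$ generate the ring $D$.

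**Lemma 2.1.** *To prove Theorem A it suffices to find a field isomorphism $\theta:M\to E$ that induces $\Xi$ on a normal subgroup $\Gamma_0$ of $J$ with trivial centralizer in $\operatorname{Bir}(X)$.*

*Proof.* Since $\theta$ preserves $\mathbb C$, for $g\in J$ the element $g^{-1}\theta^{-1}\Xi(g)\theta$ lies in $\operatorname{Bir}(X)$. It centralizes $\Gamma_0$, so it is trivial. Uniqueness follows from (C3). ∎

### Algebraic subgroups

The Zariski topology on $\operatorname{Bir}(Y)$ is the finest topology for which all algebraic families are continuous. Centralizers are closed. We use the following results.

**(F1)** The identity component $A^\circ$ of a closed subgroup $A\subset \operatorname{Bir}(Y)$ has countable index in $A$ [RUvS1, Corollary 4.11].

**(F2)** Let $A\subset\operatorname{Bir}(Y)$ be a closed connected commutative subgroup, and let $F=E^A$. Then $F$ is algebraically closed in $E$. If $V$ is an $F$-variety with function field $E$, the closure of $A$ in $\operatorname{Bir}(V_{\bar F})$ is a connected commutative algebraic group with a dense orbit [RUvS2, Theorem 3.3 and Corollary 3.11].

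**(F3)** Over an algebraically closed field, the maps of degree at most $d$ form a closed subset of $\operatorname{Bir}(\mathbb P^n)$. Algebraic subgroups have bounded degree, and a closed subgroup of bounded degree is a linear algebraic group acting rationally [BF, Corollary 2.8 and §2.6].

**(F4)** Let $H$ be an abelian variety over a finitely generated extension $F$ of $\mathbb C$. If $H(F)$ is uncountable, it contains the group of points of a nonzero complex abelian variety. This follows from the Lang–Néron theorem [LN].

We will also use Galois descent in the following form. Let $V$ be a geometrically integral $F$-variety with function field $E$. Suppose that the closure in $\operatorname{Bir}(V_{\bar F})$ of a subgroup $\Lambda\subset\operatorname{Aut}(E/F)$ is a connected algebraic group. This closure is Galois stable, and its algebraic structure is canonical [RUvS1, Theorem 1.3]. So it descends, with its rational action, to an $F$-group $G$, and $\Lambda\subset G(F)$ is Zariski dense. By Weil's regularization theorem [W], $G$ acts regularly and faithfully on some model of $E/F$.

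A faithful transitive action of a commutative group is simply transitive. Hence (F1) and (F2) give:

**Lemma 2.2.** *Let $A\subset\operatorname{Bir}(Y)$ be uncountable and equal to its own centralizer, and put $F=E^{A^\circ}$. Then $A^\circ$ has countable index in $A$. There are a nontrivial connected commutative $F$-group $H$ and an $H$-torsor $P$ with $F(P)=E$, such that $A^\circ$ is a Zariski dense subgroup of $H(F)\subset\operatorname{Bir}(Y)$.*

Finally, tori are unirational [B, §8.13]. So for every nontrivial $F$-torus $H$ there is a rational map $\varphi:\mathbb A^1_F\dashrightarrow H$, regular at $0$, with $\varphi(0)=1$ and $\varphi'(0)\neq0$. Suppose $E$ is the function field of an $H$-torsor. Then there is a nonzero $F$-derivation $\partial$ of $E$ such that
$$\varphi(zf)(e)=e+z\,f\,\partial e+O(z^2)\qquad(e\in E,\ f\in F).\tag{1}$$
Here $z$ is an indeterminate and the left side lies in $E(z)$. It specializes to $\varphi(\lambda f)(e)$ for all but finitely many $\lambda\in\mathbb C$.

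## 3. The split case

Suppose $Q(K)\ne\emptyset$, so $M=K(x)$. In this case $M\cong E$ is known from [CERUvS], but we need the more precise Theorem A.

Let $U\cong K$ be the group of translations $x\mapsto x+u$. By (C1), its normalizer consists of the $g\in J$ with $g(x)=cx+d$, where $c\in K^*$ and $d\in K$. Such a $g$ acts on $U$ by
$$u\mapsto\sigma(u)/c,\qquad \sigma=g|_K.\tag{2}$$
Thus $U$ is its own centralizer, and its normalizer is transitive on $U\smallsetminus\{1\}$.

The same holds for $A=\Xi(U)$ and its normalizer $N$. Since $N$ preserves $A^\circ\neq 1$, we have $A^\circ=A$. Lemma 2.2 then gives $A=H(F)$.

**$H$ is a vector group.** By transport of structure, $N$ acts on $H$ by semilinear automorphisms. It therefore preserves $S(F)$ and $H_u(F)$, where $S$ is the maximal torus of $H$ and $H_u$ is the maximal unipotent subgroup. So each of these two groups is trivial or equal to $A$. Recall that $A$ is divisible and torsion-free.

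Suppose $S\neq1$, and split $S$ by a finite Galois extension $\tilde F$ of $F$. Since $\tilde F^*/\mathbb C^*$ is free abelian, the divisible group $S(F)\subset(\tilde F^*)^s$ lies in $(\mathbb C^*)^s$. It is the fixed subgroup of a finite group of monomial automorphisms, hence an infinite algebraic subgroup of $(\mathbb C^*)^s$. So it has torsion, a contradiction.

By (F4), $H$ is not an abelian variety either. Hence $H_u\ne1$ and $H_u(F)=A$. By density $H=\mathbb G_a^r$. Thus $E=F(y_1,\dots,y_r)$, and $A=F^r$ is the group of translations.

**We have $r=1$.** Otherwise a transvection acts on $A$ by an operator $\rho\ne1$ with $(\rho-1)^2=0$. On $U$ this operator has the form (2) and fixes some $u_0\neq0$. So $\rho(u_0v)=u_0\sigma(v)$ and $(\sigma-1)^2=0$. For $v\in K$ and $d=\sigma(v)-v$, it follows that $\sigma^m(v^2)=(v+md)^2$ is an affine function of $m\in\mathbb Z$. Hence $d=0$, so $\rho=1$, a contradiction.

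**Conclusion.** As in [CERUvS], consider $h:x\mapsto2x$. Formula (2), applied on both sides, shows that $\Xi(h)$ fixes $F$ pointwise. Since it has infinite order, $F=E^{\Xi(h)}$.

Repeat the argument with the coordinate $1/x$, its translation group $U^-$, and $h^{-1}$. We obtain the same field $F$. So $\Xi(U)$ and $\Xi(U^-)$ are distinct maximal unipotent subgroups of $\operatorname{Aut}(E/F)=\mathrm{PGL}_2(F)$. Therefore $\Xi$ restricts to an isomorphism $\mathrm{PSL}_2(K)\to\mathrm{PSL}_2(F)$.

By the classical isomorphism theorem for these groups [O, §5.6], this isomorphism is induced by a semilinear bijection $K^2\to F^2$, hence by a field isomorphism $M\to E$. The group $\mathrm{PSL}_2(K)$ is normal in $J$, and its centralizer is $U\cap U^-=1$. Lemma 2.1 proves Theorem A in the split case.

## 4. The images of the tori

In §§4–7 we assume that **$D$ is a division algebra**. For noncentral $x\in D$ put $T_x=K(x)^*/K^*$. We call these groups the *tori* of $\Gamma$. They cover $\Gamma$, and distinct tori meet trivially.

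**Lemma 4.1.** *Let $T=L^*/K^*$ be a torus of $\Gamma$.*

1. *$T$ is uncountable, has no nontrivial divisible subgroup, and has torsion subgroup of order $2$.*
2. *An element of $\operatorname{Bir}(X)$ that centralizes an infinite subgroup of $T$ normalizes $T$.*
3. *The centralizer in $\operatorname{Bir}(X)$ of a subgroup $T_0\subset T$ of countable index is $T$.*

*Proof.* (1) The map $x\mapsto x/\bar x$ identifies $T$ with the uncountable group of elements of norm one in $L$. This group meets $\mathbb C^*$ in $\{\pm1\}$, and $L^*/\mathbb C^*$ is free abelian.

(2) By (C1) and (C2), the element comes from a $\mathbb C$-algebra automorphism $\gamma$ of $D$. We have $\gamma(x)\in K^*x$ for some $x\in L\smallsetminus K$, so $\gamma(L)=L$.

(3) Let $\gamma$ centralize $T_0$, and let $x\in L\smallsetminus K$. Infinitely many of the classes $[\lambda+x]$, $\lambda\in\mathbb C$, lie in a single coset of $T_0$. For these $\lambda$ the expression
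$$\frac{(\lambda+\gamma x)(\lambda+\bar x)}{(\lambda+\overline{\gamma x})(\lambda+x)}$$
takes a single value. So it is constant as a rational function of $\lambda$. Since $x\ne\bar x$, this forces $\gamma x=x$. Thus $\gamma$ fixes $L$ pointwise, and by the Skolem–Noether theorem it is conjugation by an element of $L^*$. ∎

**Proposition 4.2.** *For each torus $T\subset\Gamma$ there are a field $\mathbb C\subset F_T\subset E$, an anisotropic $F_T$-torus $H_T$, and an $H_T$-torsor $P_T$ with function field $E$, such that*
$$\Xi(T)=H_T(F_T).$$
*The torus $H_T$ has no proper nontrivial $F_T$-subtorus. Consequently, if $h\in T$ and $h^2\ne1$, then the powers of $\Xi(h)$ are Zariski dense in $H_T$, and $E^{\Xi(h)}=F_T$.*

*Proof.* Apply Lemma 2.2 to $A=\Xi(T)$. By Lemma 4.1(3), we have $A^\circ\subset H(F)\subset A$.

By Lemma 4.1(1), $H$ contains neither $\mathbb G_a$ nor $\mathbb G_m$ over $F$. By (F4) it is not an abelian variety. So it contains a nontrivial $F$-torus.

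*Every nontrivial $F$-subtorus $S\subset H$ equals $H$.* Suppose not. Then $W=P/S$ is a homogeneous space of positive dimension. A rational map $s:W\dashrightarrow S$ over $F$ defines a birational transformation $p\mapsto s(\bar p)\,p$ of $P$, where $\bar p$ is the image of $p$ in $W$. This transformation centralizes the infinite group $S(F)$. By Lemma 4.1(2) it normalizes $A$.

Its commutator with any $h\in H(F)$ therefore lies in $A$, and so commutes with $H(F)$. This says that the map $q\mapsto s(hq)s(q)^{-1}$ is $H(F)$-invariant, hence constant. So for each character $\chi$ of $S_{\bar F}$, the divisor of $\chi\circ s$ on $W_{\bar F}$ is invariant under $H(F)$. By density and homogeneity, this divisor is zero.

Now take a nonconstant $\varphi:\mathbb A^1_F\dashrightarrow S$, a character $\chi$ with $\chi\circ\varphi$ nonconstant, and a nonconstant $f\in F(W)$. The function $\chi\circ\varphi$ has a zero or a pole at some point of $\mathbb A^1(\bar F)$. For general $\lambda\in\mathbb C$, the function $f+\lambda$ takes this value on $W_{\bar F}$. So for $s=\varphi\circ(f+\lambda)$ the divisor of $\chi\circ s$ is nonzero, a contradiction.

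Thus $H$ is an anisotropic torus with no proper nontrivial subtorus.

*We have $A=H(F)$.* An element $g\in A$ commutes with $H(F)$. By (1), it commutes with the derivation $f\partial$ for every $f\in F$. Comparing with $f=1$ gives $g(f)=f$. So $g$ is an $F$-birational transformation of $P$ that commutes with a dense group of translations. It is therefore a translation.

For the last assertion, $h$ has infinite order by Lemma 4.1(1). The closure of $\langle\Xi(h)\rangle$ is then an $F$-subgroup of $H$ of positive dimension, so it is $H$. ∎

## 5. All the tori have the same invariant field

The next proposition is the key step. It does not involve $X$.

**Proposition 5.1.** *For $i=0,1,2,3$, let $\mathbb C\subset F_i\subset E$ be a field such that $E$ is the function field of a torsor $P_i$ under a nontrivial anisotropic $F_i$-torus $H_i$. Put $A_i=H_i(F_i)\subset\operatorname{Bir}(Y)$. Assume that*

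- *$A_0\subset A_1A_2A_3$;*
- *the equation $x_1x_2x_3=1$ with $x_i\in A_i$ has only the trivial solution.*

*Then $F_0\subset F_i$ for some $i\in\{1,2,3\}$.*

*Proof.* Suppose not. A complex vector space is not a finite union of proper subspaces, so there is $f\in F_0$ outside $F_1\cup F_2\cup F_3$. It is transcendental over each of these three fields, because they are algebraically closed in $E$. Take $\varphi$ and $\partial$ for $H_0$ as in (1), and choose $e\in E$ with $\partial e\ne0$.

*Step 1: a divisor.* Choose a smooth affine model $Y^\circ$ of $E$ with morphisms $\pi_i:Y^\circ\to B_i$ to models of $F_i$, for $i=1,2,3$. Shrink $Y^\circ$ so that:

- $f$ and $e$ are regular, and $\partial e$ is regular and invertible;
- the generic fibre of $\pi_i$ is an open subset of $P_i$;
- each dominant map $(\pi_i,f):Y^\circ\to B_i\times\mathbb A^1$ is flat.

Let $\Delta$ be a component of a nonempty fibre $\{f=c\}$. By flatness, $\Delta$ dominates each $B_i$. So its local ring $\mathcal O$ is the local ring of a point of $P_i$, for each $i=1,2,3$. Moreover
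$$e\in\mathcal O,\qquad \frac{\partial e}{f-c}\notin\mathcal O.\tag{3}$$

*Step 2: a formal relation.* All the data chosen so far, including the tori, the torsors and $\varphi$, are defined over a countable algebraically closed subfield $k\subset\mathbb C$. Denote their models over $k$ by $E^\flat,F_i^\flat,H_i^\flat,P_i^\flat,\mathcal O^\flat$. The tori $H_i^\flat$ are anisotropic, since their base changes are.

Choose $\lambda\in\mathbb C$ transcendental over $k$. By the first assumption we can write
$$x_0:=\varphi\Big(\frac{\lambda}{f-c}\Big)=x_1x_2x_3,\qquad x_i\in A_i .$$
The $x_i$ are defined over a finitely generated extension $k_1\subset\mathbb C$ of $k(\lambda)$. The field of Puiseux series in $\lambda$ over $k$ is algebraically closed and has infinite transcendence degree. So there is a $k$-embedding $k_1\to k((z))$ with $\lambda\mapsto z^m$ for some $m\geq1$.

This embedding maps the compositum $k_1E^\flat$ into $E^\flat((z))$, and $k_1F_i^\flat$ into $F_i^\flat((z))$. We may thus regard $x_i$ as a point of $H_i^\flat\big(F_i^\flat((z))\big)$.

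The map $\chi\mapsto\operatorname{ord}_z\chi(x_i)$ on characters is a Galois-invariant cocharacter of $H_i^\flat$. By anisotropy it vanishes. Hence
$$x_i\in H_i^\flat\big(F_i^\flat[[z]]\big).$$
Translation by $x_i$ is thus an automorphism of $P_i^\flat\times_{F_i^\flat}\operatorname{Spec}F_i^\flat[[z]]$. It acts on the completed local ring at the generic point of the special fibre, which is $E^\flat[[z]]$. This action is continuous, fixes $z$, and is compatible with the original action on $k_1E^\flat$. So the identity $x_0=x_1x_2x_3$, which holds on $E^\flat$, holds on $E^\flat[[z]]$.

*Step 3: comparing poles.* Reduce modulo $z$. Since $\varphi(0)=1$, we get $1=\bar x_1\bar x_2\bar x_3$ with $\bar x_i\in H_i^\flat(F_i^\flat)\subset A_i$. By the second assumption, every $\bar x_i$ is trivial.

Fix $i\in\{1,2,3\}$ and let $R$ be the coordinate ring of $P_i^\flat$. For $u\in R$ we now have $x_i(u)\in u+zR[[z]]$. Since $\mathcal O^\flat$ is a localization of $R$, it follows that $x_i$ preserves $\mathcal O^\flat[[z]]$.

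Hence $x_0$ preserves $\mathcal O^\flat[[z]]$ too. But by (1),
$$x_0(e)=e+z^m\frac{\partial e}{f-c}+O(z^{m+1}),$$
which contradicts (3). ∎

We identify $\Gamma$ with the projective space $\mathbb P(D)=\mathbb P^3(K)$, with its Zariski topology over $K$.

**Lemma 5.2.** *Let $a,b$ be linearly independent pure quaternions. There is a nonempty open set $\mathcal U\subset\Gamma$ such that every element of $\mathcal U$ lies in the same torus as some $h\in T_aT_b$ with $h^2\neq1$. Moreover $\Gamma=\mathcal U\,\mathcal U^{-1}$, and finitely many translates of $\mathcal U$ cover $\Gamma$.*

*Proof.* Write $ab=\kappa+c$ with $\kappa\in K$ and $c$ pure. Then $c$ is nonzero and anticommutes with $a$ and $b$, so $1,a,b,c$ is a basis of $D$. We have
$$(s+a)(t+b)=(st+\kappa)+ta+sb+c.$$
Let $\mathcal U$ be the set of classes $[x_0+x_1a+x_2b+x_3c]$ with $x_3(x_1x_2+\kappa x_3^2)\ne0$. For such a class take $t=x_1/x_3$, $s=x_2/x_3$ and $h=[(s+a)(t+b)]$. The two quaternions have proportional pure parts, and $h^2\ne1$ because $st+\kappa\neq0$.

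The last two assertions hold because $\mathbb P^3(K)$ is irreducible and noetherian. ∎

**Proposition 5.3.** *For every torus $T\subset\Gamma$ we have $F_T=E^{\Xi(\Gamma)}$.*

*Proof.* Write $T=T_a$ with $a$ pure. Choose a nonzero pure $b$ with $ab=-ba$. Put $\alpha=a^2$ and $\beta=b^2$, and rescale $b$ so that $\alpha\ne\beta$. Note that $\alpha+\beta=(a+b)^2\neq0$. Define
$$a'=\frac{(\alpha-\beta)a+2\alpha b}{\alpha+\beta},\qquad b'=\frac{2\beta a+(\beta-\alpha)b}{\alpha+\beta}.$$
The elements $a,b,a',b'$ are pairwise linearly independent. A direct computation gives $a'+b'=a+b$ and $b'a'=ab$. Hence
$$(t+a)(t+b)=(t+b')(t+a')\qquad\text{for all }t\in K.$$
(Such double factorizations are familiar from the theory of linkages [HSS].) Every nontrivial element of $T_a$ is of the form $[t+a]$, so
$$T_a\subset T_{b'}T_{a'}T_b .$$

Suppose $x_1x_2x_3=1$ with $x_1\in T_{b'}$, $x_2\in T_{a'}$, $x_3\in T_b$. In the basis $1,a,b,ab$, any product $(s+b')(t+a')$ has last coordinate $1$, so it does not lie in $K(b)$. Thus $x_1$ or $x_2$ is trivial. Since distinct tori meet trivially, all three are trivial.

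Proposition 5.1 now gives a torus $T'\ne T$ with $F_T\subset F_{T'}$. So $\Xi(TT')$ fixes $F_T$ pointwise.

Apply Lemma 5.2 to $T$ and $T'$. Each $g\in\mathcal U$ lies in a torus $T''$ that contains some $h\in TT'$ with $h^2\neq1$. By Proposition 4.2,
$$F_T\subset E^{\Xi(h)}=F_{T''}.$$
So $\Xi(g)$ fixes $F_T$ pointwise. As $\mathcal U$ generates $\Gamma$, we get $F_T\subset E^{\Xi(\Gamma)}$. The reverse inclusion is clear. ∎

From now on put $F=E^{\Xi(\Gamma)}$ and $n=\operatorname{trdeg}(E/F)\geq1$. Every $H_T$ is an $F$-torus of dimension $n$.

## 6. The generic fibre is a Weil restriction

**Proposition 6.1.** *There are a field extension $K'/F$ of degree $n$ and a smooth conic $Q'$ over $K'$ such that $E$ is the function field of the Weil restriction $R_{K'/F}Q'$. The group $G=R_{K'/F}\operatorname{Aut}(Q')$ satisfies $\Xi(\Gamma)\subset G(F)$, and each $H_T$ is a maximal torus of $G$.*

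*Proof.* Fix distinct tori $T_1,T_2\subset\Gamma$, write $H_i=H_{T_i}$, and take $\mathcal U$ from Lemma 5.2. A torsor under a torus is geometrically rational. So we may regard $\operatorname{Aut}(E/F)$ as a subgroup of $\operatorname{Bir}(\mathbb P^n_{\bar F})$.

*Step 1: $\Xi(\Gamma)$ has bounded degree.* By (F3), the sets
$$Z_d=\{(x,y)\in (H_1\times H_2)_{\bar F}:\ \deg\big((xy)^m\big)\le d\ \text{ for all }m\in\mathbb Z\}$$
are closed. If $(x,y)$ is an $F$-point, then $xy$ lies in $\Xi(\Gamma)$, hence in some algebraic group $H_T$. So the $Z_d$ cover the $F$-points.

Since $F$ is uncountable and $H_1\times H_2$ is $F$-unirational, countably many proper closed subsets cannot cover the $F$-points. Hence $Z_d=(H_1\times H_2)_{\bar F}$ for some $d$.

Suppose a torus $T$ contains some $h\in T_1T_2$ with $h^2\ne1$. The powers of $\Xi(h)$ are dense in $H_T$, so all elements of $\Xi(T)$ have degree at most $d$. By Lemma 5.2, all elements of $\Xi(\Gamma)$ have degree at most $d^2$.

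By (F3) and descent, the closure of $\Xi(\Gamma)$ is a linear algebraic $F$-group $G$. It is connected, being generated by the $H_T$. It acts faithfully on a model of $E/F$, with an open orbit $O$. Each $H_T$ acts simply transitively on a dense open set, so it is its own centralizer in $G$. In particular it is a maximal torus.

*Step 2: $\dim G\le3n$.* Consider the triples $(x,y,g)\in H_1\times H_2\times G$ such that the centralizer of $xy$ in $G$ has dimension $n$ and contains $g$. They form a constructible set of dimension at most $3n$. By Proposition 4.2 and Lemma 5.2, its projection to $G$ contains $\Xi(\mathcal U)$. This set is dense in $G$, because finitely many of its translates cover $\Xi(\Gamma)$.

*Step 3: $G$ is semisimple of type $A_1^n$.* The radical $R$ of $G$ is defined over $F$. Since $\Gamma$ is not solvable, $R$ contains no maximal torus of $G$. By Proposition 4.2, $H_1\cap R$ is therefore finite, so $G/R$ has rank $n$. A semisimple group of rank $n$ has dimension at least $3n$, with equality only in type $A_1^n$. Step 2 now gives the claim.

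*Step 4: $O$ is the flag variety.* Let $\mathfrak q\subset\mathfrak{sl}_2^{\,n}$ be the Lie algebra of a geometric point stabilizer. It has dimension $2n$. By faithfulness it contains none of the $n$ factors.

Suppose $\mathfrak q$ surjects onto exactly $p$ factors. Its projection to the product of these factors is semisimple. A Levi subalgebra $\mathfrak l\subset\mathfrak q$ maps onto this projection, and maps to zero in the other factors. So the projection equals $\mathfrak l$.

Each of the $p$ factors receives exactly one simple ideal of $\mathfrak l$. Each such ideal maps onto at least two factors, since $\mathfrak q$ contains no factor. Therefore
$$2n=\dim\mathfrak q\le \tfrac32p+2(n-p).$$
So $p=0$, and $\mathfrak q$ is a Borel subalgebra.

Thus $O$ is the variety of Borel subgroups of $G$, and $G$ is adjoint because it acts faithfully. An adjoint group of type $A_1^n$ is a product of Weil restrictions of forms of $\mathrm{PGL}_2$. There is only one factor, because the maximal torus $H_1$ has no proper nontrivial $F$-subtorus. Hence $G=R_{K'/F}\operatorname{Aut}(Q')$ and $O=R_{K'/F}Q'$. ∎

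## 7. The degree $n$ equals one

We use the following standard description. Let $L/K$ be a quadratic subfield of the quaternion algebra of a conic. The complement in the conic of the fixed locus of $L^*/K^*$ is a torsor under the norm-one torus of $L/K$. So it has the form
$$\{z\in L:\ z\bar z=\beta\},\qquad\beta\in K^*.\tag{4}$$
The unique involution in $L^*/K^*$ acts by $z\mapsto-z$.

### An involution of $X$ with small centralizer

The argument adapts the classical use of adjoint linear systems of fixed curves of plane Cremona transformations. We need two standard facts about rational differential forms of top degree [KM, §2.3 and proof of Proposition 5.20].

**(V1)** On a smooth variety, a form with at most simple poles along a smooth divisor, and no other poles, is regular along every exceptional divisor over the variety.

**(V2)** In a finite extension of function fields, let $w'$ extend a divisorial valuation $w$ with ramification index $e$. Then $\operatorname{ord}_{w'}\omega+1=e\,(\operatorname{ord}_w\omega+1)$.

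**Lemma 7.1.** *There is a nonzero pure quaternion $j\in D$ with the following property. Put $L=K(j)$. A smooth projective model $\tilde B$ of $L$ carries nonzero regular top forms that are anti-invariant under $\operatorname{Gal}(L/K)$ and whose ratios generate $K$.*

*Proof.* Choose nonzero anticommuting pure quaternions $a,b$, with $a^2=\alpha_0$ and $b^2=\beta_0$. Let $B$ be a smooth projective model of $K$. It has positive dimension, since $D$ is a division algebra. Let $Z$ be the divisor of zeros of $\alpha_0$, and choose a smooth divisor $S\neq0$ such that $K_B+S-Z$ is very ample.

Choose $f\in K$ such that $\rho=\beta_0f^2/\alpha_0$ has a pole of order at least $2$ along each component of $S$. Let $B'\to B$ be a smooth projective model on which $\rho$ is a morphism to $\mathbb P^1$. Choose $\mu\in\mathbb C^*$ such that the fibre $R=\{1+\mu^2\rho=0\}$ is smooth. Put
$$j=a+\mu fb,\qquad\text{so that}\qquad j^2=\alpha_0(1+\mu^2\rho).$$

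Let $\omega\in H^0(B,K_B+S-Z)$, viewed as a rational top form. Locally on $B$, the form $\omega^2/\alpha_0$ is a regular multiple of the square of a generator of $K_B+S$. By (V1), its only poles on $B'$ lie along the strict transform of $S$, and they have order at most $2$. These poles are cancelled by the zeros of $(1+\mu^2\rho)^{-1}$. So on $B'$ the form $\omega^2/j^2$ has at most a simple pole along $R$, and no other pole.

We claim that $\eta=\omega/j$ is regular at every divisorial valuation $w$ of $L$. This is clear if the centre of $w$ on $B'$ is not contained in $R$. Otherwise take local coordinates with $R=\{x_1=0\}$. Then $\eta^2$ is a regular multiple of
$$x_1\Big(\frac{dx_1}{x_1}\wedge dx_2\wedge\dots\wedge dx_{\dim B}\Big)^2 .$$
Hence $2\operatorname{ord}_w\eta\ge1-2$, and so $\operatorname{ord}_w\eta\geq0$.

The forms $\eta$ are anti-invariant. Their ratios generate $K$ by very ampleness. ∎

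**Proposition 7.2.** *For $j$ as in Lemma 7.1, the centralizer in $\operatorname{Bir}(X)$ of the involution $\iota=[j]$ normalizes $T_j$.*

*Proof.* The fixed locus of $\iota$ on $Q$ is a closed point with residue field $L$. Let $v$ be the corresponding divisorial valuation of $M$.

By (4), the field $M'=M\otimes_KL$ equals $L(z)=\mathbb C(\tilde B\times\mathbb P^1)$. The involution of $M'/M$ conjugates $L$ and sends $z$ to $\beta/z$. The valuations above $v$ are $z=0$ and $z=\infty$.

*The valuation $v$ determines $K$.* Let $\mathcal W$ be the space of top forms of $M$ that have at most a simple pole at $v$ and no pole at any other divisorial valuation. On $Q$, the $1$-forms with at most a simple pole at $v$ and no other pole form a one-dimensional $K$-vector space. So all ratios of nonzero elements of $\mathcal W$ lie in $K$.

Conversely, let $\eta$ be as in Lemma 7.1. The form $\eta\wedge dz/z$ is invariant under $\operatorname{Gal}(M'/M)$, so it descends to $M$. By (V1) on $\tilde B\times\mathbb P^1$ and by (V2), it lies in $\mathcal W$. Thus the ratios of elements of $\mathcal W$ generate exactly $K$.

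*The centralizer fixes $v$.* Let $g\in\operatorname{Bir}(X)$ commute with $\iota$, and put $w=g(v)$. The residue field of $w$ is $\mathbb C$-isomorphic to $L$. Moreover $\iota$ fixes $w$ and acts trivially on this residue field.

Suppose $w$ is nontrivial on $K$. An extension $w'$ of $w$ to $M'$ is then either exceptional over $\tilde B\times\mathbb P^1$, or given by a divisor of the form $W\times\mathbb P^1$. In both cases its residue field is ruled; in the first case this is Abhyankar's lemma [K, VI.1.2]. But this field is a finite extension of a copy of $L$, so it has a nonzero regular top form. This is a contradiction.

So $w$ is a closed point of $Q$ contained in the fixed locus of $\iota$. That is, $w=v$.

It follows that $g$ preserves $\mathcal W$, and hence $K$. The corresponding automorphism of $D$ sends $j$ into $K^*j$, so it preserves $L$. ∎

### Involutions of a Weil restriction

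**Proposition 7.3.** *Suppose $n\ge2$. For every torus $T\subset\Gamma$, some element of $\operatorname{Bir}(Y)$ commutes with the involution in $\Xi(T)$ and does not normalize $\Xi(T)$.*

*Proof.* By Proposition 6.1, $H_T$ is the Weil restriction of an anisotropic maximal torus of $\operatorname{Aut}(Q')$. This torus corresponds to a quadratic extension $L'=K'(i)$ with $i^2\in K'$. After multiplying $i$ by a general element of $K'$, we may assume that $i^2$ has $n$ distinct conjugates over $F$.

By (4), the torsor $P=P_T$ is $\{z\in L':z\bar z=\beta\}$ for some $\beta\in K'^*$, viewed as an $F$-variety. The involution is $z\mapsto-z$. Define regular functions $u,w$ on $P$ and a rational map $\psi:P\dashrightarrow P$ over $F$ by
$$u=\operatorname{Tr}_{L'/F}(z),\qquad w=\operatorname{Tr}_{L'/F}(iz),\qquad \psi(z)=z\,\frac{w-iu}{w+iu}.$$
Clearly $\psi(-z)=-\psi(z)$.

The embeddings of $L'$ in $\bar F$ come in $n$ conjugate pairs. They give $P_{\bar F}=\operatorname{Spec}\bar F[z_1^{\pm1},\dots,z_n^{\pm1}]$ and
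$$u=\sum_{m}\Big(z_m+\frac{\beta_m}{z_m}\Big),\qquad w=\sum_m r_m\Big(z_m-\frac{\beta_m}{z_m}\Big),\qquad z_m\circ\psi=z_m\frac{w-r_mu}{w+r_mu}.$$
Here the $\beta_m$ are nonzero, and the $r_m^2$ are nonzero and distinct.

*The map $\psi$ is a birational involution.* At a point $z_m=\pm\sqrt{-\beta_m}$ with suitable signs, we have $u=0$ and $w\ne0$. The map $\psi$ is regular at this point and fixes it. So $w\circ\psi\neq0$, and $\psi\circ\psi$ is defined. Taking traces in $\psi(z)(w+iu)=z(w-iu)$ gives
$$w\cdot(u\circ\psi)+u\cdot(w\circ\psi)=0.$$
Thus $\psi$ changes the sign of $u/w$, and therefore $\psi\circ\psi=\mathrm{id}$.

*The map $\psi$ does not normalize $H_T(F)$.* If it did, $z_1\circ\psi$ would be an eigenfunction of a dense group of translations. It would have no zeros or poles on $P_{\bar F}$, so it would be a constant times a monomial. The Laurent polynomials
$$w-r_1u=-\frac{2r_1\beta_1}{z_1}+\sum_{m\ge2}\Big((r_m-r_1)z_m-\frac{(r_m+r_1)\beta_m}{z_m}\Big),$$
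$$w+r_1u=2r_1z_1+\sum_{m\ge2}\Big((r_m+r_1)z_m-\frac{(r_m-r_1)\beta_m}{z_m}\Big)$$
would then differ by a monomial factor. But the part of lowest degree in $z_1$ has one term in the first polynomial, and $2(n-1)\geq2$ terms in the second. This is a contradiction. ∎

Applied to $T=T_j$, Propositions 7.2 and 7.3 show that **$n=1$**. By Proposition 6.1, $F$ is a conic bundle structure on $Y$, and $\Xi(\Gamma_K)\subset\Gamma_F$.

## 8. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* We have shown, in both the split and the non-split case, that $\Xi(\Gamma_K)\subset\Gamma_F$ for some conic bundle structure $F$ on $Y$. Apply this to $\Xi^{-1}$ and $F$. We get
$$\Gamma_K\subset\Xi^{-1}(\Gamma_F)\subset\Gamma_{K''}$$
for a conic bundle structure $K''$ on $X$. Taking fixed fields gives $K''\subset K$. These fields have the same transcendence degree and are algebraically closed in $M$, so they are equal. Hence
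$$\Xi(\Gamma_K)=\Gamma_F .$$

If either conic is split, we conclude by §3 applied to $\Xi$ or to $\Xi^{-1}$. So assume that both quaternion algebras, $D$ over $K$ and $D'$ over $F$, are division algebras. We finish with a classical argument from projective geometry.

The tori of $\Gamma_K=\mathbb P(D)$ are exactly the centralizers in $\Gamma_K$ of the elements $h$ with $h^2\ne1$. They are also exactly the projective lines through $1$. So the lines of $\mathbb P(D)$ are the left cosets of the tori. The same holds for $D'$. Hence $\Xi:\mathbb P(D)\to\mathbb P(D')$ is a collineation.

By the fundamental theorem of projective geometry, it is induced by a semilinear bijection $\gamma:D\to D'$. Normalize it by $\gamma(1)=1$. For fixed $x\ne0$, the semilinear maps $y\mapsto\gamma(xy)$ and $y\mapsto\gamma(x)\gamma(y)$ induce the same collineation and agree at $y=1$. So they are equal, and $\gamma$ is a ring isomorphism.

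By (C2), $\gamma$ gives a field isomorphism $\theta:M\to E$ that induces $\Xi$ on $\Gamma_K$. Now (C3) and Lemma 2.1 finish the proof. ∎

*Proof of Corollary B.* (1) The first assertion is immediate from Theorem A. A smooth cubic of dimension at least $2$ contains a line, and projection from that line gives a conic bundle structure. For a quadric fibration of relative dimension at least $2$, project the generic fibre from a general line.

(2) By (1), the groups are isomorphic if and only if $X'$ is birational to some $X^\tau$. Birational smooth cubic threefolds have isomorphic polarized intermediate Jacobians, and are then isomorphic by the Torelli theorem [CG].

(3) The bijection is $K\mapsto F$, defined by $\Xi(\Gamma_K)=\Gamma_F$.

(4) The conic bundle is the maximal rationally connected fibration of $X$, so $J_K=\operatorname{Bir}(X)$. Apply Theorem A with $Y=X$. ∎

## 9. Proof of Theorem C

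We may assume that $X$ is smooth and projective. For a smooth projective variety $W$, let $H^2_{\rm tr}(W)$ be the smallest rational Hodge substructure of $H^2(W,\mathbb Q)$ whose complexification contains $H^{2,0}(W)$. Birational transformations act on it, compatibly with their action on $2$-forms. We have
$$H^2_{\rm tr}(X\times V)=H^2_{\rm tr}(X)\oplus H^2_{\rm tr}(V).$$

A very general quartic surface $V$ has the following three properties.

- $\operatorname{Bir}(V)=\operatorname{Aut}(V)$ is trivial.
- $V$ contains infinitely many rational curves [Ch].
- The irreducible Hodge structure $H^2_{\rm tr}(V)$ is not a summand of $H^2_{\rm tr}(X)$. Indeed, only countably many periods give any fixed rational Hodge structure.

Let $g\in\operatorname{Bir}(X\times V)$, and let $\sigma$ be the pullback of the symplectic form of $V$. By the third property, $g$ multiplies $\sigma$ by a constant. So $g$ preserves the field
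$$\{f\in\mathbb C(X\times V):df\wedge\sigma=0\}=\mathbb C(V).$$
By the first property it fixes this field pointwise. Thus $g$ is an algebraic family $(g_v)$ in $\operatorname{Bir}(X)$, parametrized by a dense open subset of $V$.

By hypothesis, this family is constant along rational curves. So for general $x\in X$, the rational map $v\mapsto g_v(x)$ is constant on infinitely many rational curves of $V$. If it were nonconstant, some pencil on $V$ would have infinitely many rational curves among the components of its members. Then $V$ would be uniruled, which it is not. Hence $g_v$ is independent of $v$, and $g\in\operatorname{Bir}(X)$. ∎
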